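\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{deaf}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title{The nonideal Rayleigh gas at positive density:\\ breakdown of normal diffusion in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

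\begin{document}
\maketitle

\begin{abstract}
We consider a mixture of tagged and untagged hard disks in thermal equilibrium, at an arbitrary fixed density. At vanishing density, tagged particles decorrelate and diffuse, and their empirical measure has Gaussian fluctuations. We prove that in two dimensions this picture is impossible at every positive density. In the diffusive scaling, suppose that the Green--Kubo integrals of shear viscosity and self-diffusion are bounded uniformly in the wave number, and that one tagged disk converges to a Brownian motion. Then the empirical measure of the tagged disks violates the law of large numbers, and the equilibrium fluctuation fields have no Gaussian limit.

Normal hydrodynamics can therefore emerge only on a time scale much shorter than the diffusive one, that is, with transport coefficients that diverge with the size of the system. This is a rigorous form, for the deterministic dynamics, of the anomaly discovered by Alder and Wainwright. The proof uses no expansion in the density.
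\end{abstract}

\section{Introduction: model and main results}\label{sec:intro}

\subsection{Mathematical context}

Kinetic theory aims at deducing the laws of diffusion and of fluid motion from Newton's equations. In 1975, Oscar Lanford derived the Boltzmann equation from hard spheres for short times~\cite{Lanford}. In 1980, with Henk van Beijeren, Joel Lebowitz and Herbert Spohn, he obtained the linear Boltzmann equation, for all times, for a particle tagged in a gas at equilibrium~\cite{BLLS}. This system is the \emph{nonideal Rayleigh gas}.

In 2016, Thierry Bodineau, Isabelle Gallagher and Laure Saint-Raymond showed that the tagged particle converges to a Brownian motion~\cite{BGS16}, and they then derived the Stokes--Fourier equations from hard disks~\cite{BGS17}. With Sergio Simonella, they described fluctuations and large deviations~\cite{BGSS23} and reached linear fluctuating hydrodynamics~\cite{BGSS24}. Out of equilibrium, the restriction to short times was removed by Yu Deng, Zaher Hani and Xiao Ma~\cite{DHM1,DHM2}, and for the fluctuations in~\cite{OAI}. Florent Foug\`eres recently studied a Rayleigh gas with many tagged particles. He proved a law of large numbers for their empirical measure~\cite{Fou1}. For short times, he also showed that they fluctuate like independent particles as soon as they form a vanishing fraction of the gas~\cite{Fou2}.

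In all these works the volume fraction of the gas tends to zero. The question behind them is whether their conclusions describe a gas of \emph{fixed} density, observed on hydrodynamic scales~\cite{Spohn}.

In two dimensions the answer has long been expected to be negative. In 1970, Berni Alder and Thomas Wainwright observed numerically that the velocity autocorrelation of a hard disk decays like $1/t$, so that its Green--Kubo integral diverges~\cite{AW}. Mode coupling and ring kinetic theory explain this by the vortices that carry the disk~\cite{EHL,DC}. Self-consistent versions of these theories predict coefficients growing like the square root of a logarithm~\cite{WAG,FNS}.

Rigorous results in the plane concern stochastic dynamics. Claudio Landim, Jos\'e Ram\'irez and Horng-Tzer Yau proved that the viscosity of a lattice gas diverges~\cite{LRY}. A Brownian particle advected by the curl of the Gaussian free field is superdiffusive~\cite{TV,CHT,ABK}. These proofs rely on the dissipation produced by the noise. For Hamiltonian systems, one can bound transport from below by projecting a current on slow quantities. This idea of Peter Mazur~\cite{Mazur} was applied to products of conserved densities by Benjamin Doyon~\cite{Doyon}, in one dimension and under clustering assumptions. We know of no rigorous result on the anomaly for a deterministic gas in the plane, which is the critical dimension.

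The present work proves that the classical description of the planar gas is contradictory at every positive density. The mechanism is the following. In the diffusive scaling, the empirical velocity field is a white noise of order one. By exchangeability, this field is also the mean current carried by one disk. One thus expects neighbouring disks to be advected together, as in the model of~\cite{DFV}, and to remain correlated.

This reasoning has a gap, because a mean current only constrains line integrals along the trajectory. A disk could carry the current by running through very small loops, as bound charges do in a magnet, while its displacement ignores the flow. Such \emph{area anomalies} do occur in diffusive limits of deterministic dynamics~\cite{KM}, and nothing is known about them for hard disks. We exclude this scenario. Loops produce a current of the form $\nabla^\perp m$, and finite Green--Kubo integrals bound $m$ in $L^2$. But the stream function of a planar white noise is the Gaussian free field, whose variance diverges logarithmically. The same logarithm underlies the Mermin--Wagner theorem~\cite{MW}.

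The rest of Section~\ref{sec:intro} defines the model and states the results. Section~\ref{sec:flow} computes the correlation between one trajectory and the thermal flow. Section~\ref{sec:loops} contains the main estimate, which controls the loops. The theorems are deduced in Section~\ref{sec:proofs}, and Appendix~\ref{app} proves a sampling inequality.

\subsection{Microscopic hard disk model}

We consider $N$ disks of diameter $\varepsilon$ on the torus $\T^2=\R^2/\Z^2$, with positions $x_i$ and velocities $v_i$. The positions belong to
\[
\mathcal X_N^\varepsilon\doteq\bigl\{(x_1,\dots,x_N)\in\T^{2N}\ ;\ d(x_i,x_j)>\varepsilon\ \text{ for all } i\ne j\bigr\}.
\]
The disks move freely until two of them touch. With $\omega=(x_i-x_j)/\varepsilon$, their velocities then become
\[
v_i'=v_i-\langle v_i-v_j,\omega\rangle\,\omega,\qquad v_j'=v_j+\langle v_i-v_j,\omega\rangle\,\omega .
\]
This flow is defined for all times for almost every initial state, and it preserves the Gibbs measures~\cite{Alexander}. We work at fixed density,
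\begin{equation}\label{eq:scaling}
N\varepsilon^2=\phi,\qquad N\to\infty ,
\end{equation}
where $\phi$ is any positive number below the close packing value $2/\sqrt3$.

The gas is at equilibrium in the frame of its centre of mass. Under the probability $\Pro$, the initial positions are uniformly distributed in $\mathcal X_N^\varepsilon$, and
\begin{equation}\label{eq:velocities}
v_i(0)=\theta\Bigl(w_i-\frac1N\sum_{j=1}^N w_j\Bigr),
\end{equation}
where the $w_i$ are independent standard Gaussian vectors, independent of the positions. By Galilean invariance, this law is stationary too. It is also symmetric in the labels. Setting the total momentum to zero removes a trivial source of correlation, namely the drift of the whole gas.

Multiplying the velocities by a constant amounts to accelerating time, so the thermal speed $\theta=\theta_N$ selects the time scale of observation. The mean free path is of order $N^{-1/2}$. Hence the \emph{diffusive scaling}, in which finite molecular transport coefficients act on the whole torus in a time of order one, is $\theta\sim\sqrt N$. We call
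\[
\Pe\doteq\theta/\sqrt N
\]
the \emph{P\'eclet number}. It is the size of a Fourier coefficient of the empirical momentum, and it tends to zero in the regime of~\cite{BGS16}.

\subsection{Statistical description of the mixture}

Let $\varphi_0:\T^2\to[0,2]$ be a continuous profile, and let $1\le\lambda\le N/2$. Given the initial state of the gas, we draw independent tags $L_i\in\{0,1\}$ such that $L_i=1$ with probability $\lambda\varphi_0(x_i(0))/N$. The tags have no effect on the motion. This is a canonical analogue of the mixture of~\cite{Fou1,Fou2}, and the Rayleigh regime is $1\ll\lambda\ll N$. The \emph{empirical measure of the tagged disks} is
\[
\tilde\pi_t[h]\doteq\frac1\lambda\sum_{i=1}^N L_i\,h(x_i(t)).
\]
Fick's law is the assertion that $\tilde\pi_t$ converges in probability to the solution of a heat equation with initial datum $\varphi_0$.

We write $\Lambda\doteq2\pi\Z^2$ for the set of wave vectors. When $\varphi_0=1$, we set $\alpha=\lambda/N$ and define the \emph{fluctuation field of the tags} by its Fourier modes
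\[
\zeta_t(k)\doteq\frac1{\sqrt{N\alpha(1-\alpha)}}\sum_{i=1}^N(L_i-\alpha)\,e^{\mathrm ik\cdot x_i(t)},\qquad k\in\Lambda .
\]
For $p\in\Lambda\setminus\{0\}$, let $e_p\doteq p^\perp/|p|$. The \emph{shear modes} of the gas are
\[
u_p(t)\doteq\frac1{\theta\sqrt N}\sum_{j=1}^N e_p\cdot v_j(t)\,e^{-\mathrm ip\cdot x_j(t)} .
\]
They are centred and satisfy $\E|u_p|^2\le1$. Linear fluctuating hydrodynamics asserts that $(\zeta,u)$ converges to a Gaussian process.

\subsection{Transport coefficients}

Let $Y(t)\doteq\int_0^tv_1(s)\,\dd s\in\R^2$ be the displacement of the first disk. The \emph{self-diffusion coefficient} and the \emph{shear viscosity}, at a given wave vector and time, are
\begin{equation}\label{eq:coeff}
D_N(k,t)\doteq\frac1{4t}\,\E\Bigl|\int_0^te^{\mathrm ik\cdot x_1(s)}v_1(s)\,\dd s\Bigr|^2,
\qquad
\nu_N(p,t)\doteq\frac{\E|u_p(t)-u_p(0)|^2}{2|p|^2t}.
\end{equation}
These are the usual Green--Kubo integrals. Indeed, by stationarity,
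\[
D_N(k,t)=\frac12\int_0^t\Bigl(1-\frac st\Bigr)\re\E\bigl[e^{\mathrm ik\cdot Y(s)}\,v_1(s)\cdot v_1(0)\bigr]\dd s .
\]
Likewise, by conservation of momentum, $(u_p(t)-u_p(0))/|p|$ is, up to a phase, the time integral of the shear stress at wave vector $p$.

\begin{deaf}[Normal transport]\label{def:normal}
The gas has \emph{normal transport at the speed $\theta_N$} if there is $\Gamma>0$ such that the following three properties hold.
\begin{enumerate}
\item[(N1)] For every $t\in(0,1]$ and $p\in\Lambda\setminus\{0\}$, one has $\limsup_N\nu_N(p,t)\le\Gamma$.
\item[(N2)] For every $t\in(0,1]$, one has $\limsup_N\ \sup_{|k|\le\theta_N/\Gamma}D_N(k,t)\le\Gamma$.
\item[(N3)] The path $Y$ converges in law in $C([0,1],\R^2)$ to a Brownian motion.
\end{enumerate}
\end{deaf}

The length $\Gamma/\theta_N$ plays the role of the mean free path, so (N2) concerns only larger wavelengths. The classical limit objects satisfy these bounds. A mode with covariance $e^{-\nu|p|^2|t|}$ gives $\nu_N\le\nu$. For a Brownian motion with generator $D\Delta$, the longitudinal and transverse components of the Stratonovich integral in~\eqref{eq:coeff} each have second moment at most $2Dt$, which gives $D_N\le D$.

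\subsection{Main results: failure of Fick's law and of Gaussian fluctuations}

In the next three statements, the density $\phi>0$ is fixed and $\lambda=\lambda_N$ is any sequence in $[1,N/2]$.

\begin{theo}[Failure of the law of large numbers]\label{theo:LLN}
Assume that the gas has normal transport at a speed $\theta_N$ such that $\liminf_N\Pe>0$, for instance in the diffusive scaling. Then there exist $T>0$ and a finite family $\mF$ of pairs $(\varphi_0,h)$ of real trigonometric polynomials, with $0\le\varphi_0\le2$ and $|h|\le1$, such that for every $t\in(0,T]$ and all large $N$,
\begin{equation}\label{eq:var}
\max_{(\varphi_0,h)\in\mF}\Var\bigl(\tilde\pi_t[h]\bigr)\ \ge\ \frac{\Pe^2\,t^2}{49}.
\end{equation}
If $\lambda\to\infty$, then for every $t\in(0,T]$ at least one of these random variables does not converge in probability to a constant. Moreover, two given disks do not become independent.
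\end{theo}

\begin{theo}[Non-Gaussian fluctuations]\label{theo:fluct}
Under the same assumptions, take $\varphi_0=1$. There is a finite set $\mathcal P$ of pairs of wave vectors such that for every $t\in(0,T]$ and all large $N$,
\begin{equation}\label{eq:triple}
\max_{(p,k)\in\mathcal P}\ \bigl|\E\bigl[u_p(0)\,\zeta_0(p-k)\,\zeta_t(k)\bigr]\bigr|\ \ge\ \Pe\;t .
\end{equation}
The finite-dimensional marginals of $(\zeta,u)$ do not converge to those of a Gaussian process along any subsequence.
\end{theo}

Thus the decorrelation of tagged particles found in~\cite{Fou2} at low density has no counterpart in the diffusive limit of a planar gas of positive density, however small their proportion. Read in the other direction, the two theorems constrain the time scale.

\begin{coro}[Divergence of the transport coefficients]\label{cor:div}
Assume that the gas has normal transport at some speed $\theta_N$. Assume also either Fick's law, for some $\lambda_N\to\infty$ and all smooth $(\varphi_0,h)$, or the convergence of $(\zeta,u)$ to a Gaussian process. Then
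\[
\theta_N/\sqrt N\longrightarrow0 .
\]
\end{coro}

A macroscopic coefficient $D>0$ equals $D/(\theta_N\varepsilon)=D/(\Pe\sqrt\phi)$ in molecular units, where the diameter and the thermal speed are one. The corollary says that this quantity tends to infinity with the size of the system. Mode coupling theory suggests that the hypotheses of the corollary do hold, with $\Pe$ of order $(\log N)^{-1/2}$.

These results follow from an estimate valid at finite $N$ and on every scale. Define the periodic vector field
\[
g(y)\doteq\frac1{2\pi}\bigl(\sin2\pi y_1,\ \sin2\pi y_2\bigr),
\]
which is close to $y$ for small $y$, and the \emph{collective displacement}
\[
F_p(t)\doteq\frac1N\sum_{j=1}^Ne^{\mathrm ip\cdot x_j(0)}\;e_p\cdot g\bigl(x_j(t)-x_j(0)\bigr).
\]
For $2\pi\le K_0\le K$, set
\[
\mW\doteq\{p\in\Lambda\ ;\ K_0\le|p|\le K\},\qquad\Sigma\doteq\sum_{p\in\mW}|p|^{-2}.
\]

\begin{theo}[Advection on every scale]\label{theo:quant}
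There is an absolute constant $C_1$ with the following property. Let $\Gamma,t>0$ and $K_0\ge2\pi$, and let $K$ satisfy
\begin{equation}\label{eq:window}
K\le\min\bigl(\varepsilon^{-1},(\Gamma t)^{-1/2}\bigr),\qquad
\log\frac K{K_0}\ \ge\ M\doteq\frac{C_1}\phi\Bigl(1+\frac{\Gamma^2}{\Pe^2}\Bigr).
\end{equation}
Assume that
\begin{enumerate}
\item[\rm(H1)] $\frac1t\int_0^t\E|u_p(s)-u_p(0)|^2\,\dd s\le\frac12$ for every $p\in\mW$;
\item[\rm(H2)] $D_N(k,t)\le\Gamma$ for every $k\in\Lambda$ with $|k|\le\theta/\Gamma$;
\item[\rm(H3)] $\Pro\bigl(\sup_{s\le t}|Y(s)|\ge2^j\sqrt{\Gamma t}\bigr)\le2^{-6j}$ for every integer $j\ge1$ with $2^j\sqrt{\Gamma t}\le1$.
\end{enumerate}
Then
\begin{equation}\label{eq:main}
\sum_{p\in\mW}\frac{\re\E[u_p(0)F_p(t)]}{|p|^2}\ \ge\ \frac12\,\Pe\;t\,\Sigma,
\qquad\text{and}\qquad
\sum_{p\in\mW}\E|F_p(t)|^2\ \ge\ \frac14\,\Pe^2K_0^2\,t^2 .
\end{equation}
\end{theo}

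Condition (H1) holds if $\nu_N(p,s)\le\Gamma$ for $p\in\mW$ and $s\le t$, and if $K^2\Gamma t\le1/2$. Choose $\Pe=1$, $K=(2\Gamma t)^{-1/2}$ and $K_0=e^{-M}K$. The second bound in~\eqref{eq:main} then becomes $e^{-2M}t/(8\Gamma)$, while $\E|Y(t)|^2\le4\Gamma t$. So a fraction of the mean square displacement that depends neither on $t$ nor on $N$ is collective. The breakdown is therefore not a finite size effect: it occurs on every scale between the molecular one and the size of the box.

Let us state what is not proved. Our results show that the classical properties are incompatible, and do not say which of them fails in the diffusive scaling. They give neither the $1/t$ tail nor the rate $\sqrt{\log N}$. They use the bound on $D_N(k,t)$ at nonzero wave vectors, and not only the mean square displacement. In a three-dimensional box, the diffusive scaling has $\Pe\sim N^{-1/6}$ and the argument gives no obstruction.

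\begin{rema}[Thin films]
The collisions enter the proofs only through the stationarity and the symmetry of $\Pro$, and the hard core only through Lemma~\ref{lem:sampling}. Consider hard spheres in dimension $d\ge3$ in the film $\T^2\times(\R/m\varepsilon\Z)^{d-2}$, where the thickness $m\ge3$ is an arbitrary fixed number of diameters. Lemma~\ref{lem:sampling} still holds for the planar projections of the centres. All the statements above therefore hold for the planar components of the motion, with constants depending on $m$ and $d$.
\end{rema}

In the sequel, $C$ denotes absolute constants and $\|\cdot\|_q$ is the norm of $L^q(\Pro)$.

\section{Correlation of a trajectory with the thermal flow}\label{sec:flow}

Throughout this section we assume $K\varepsilon\le1$.

\subsection{A random Stokes flow}

We test the trajectory of the first disk against the random vector field
\begin{equation}\label{def:U}
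U(x)\doteq\sum_{p\in\mW}\frac{u_p(0)}{|p|^2}\,e_p\,e^{\mathrm ip\cdot x}
=\frac1{\theta\sqrt N}\sum_{j=1}^N\mO\bigl(x-x_j(0)\bigr)\,v_j(0),
\end{equation}
where
\[
\mO(x)\doteq\sum_{p\in\mW}\frac{e_p\otimes e_p}{|p|^2}\,e^{\mathrm ip\cdot x}
\]
is a truncated Oseen tensor. Since $\mW=-\mW$, both $\mO$ and $U$ are real. The field $U$ is the Stokes flow driven by the initial momentum of the gas, and its curl is a truncated free field.

\begin{lemm}[Static estimates]\label{lem:static}
For every deterministic $y\in\T^2$, one has at the point $x=x_1(0)+y$
\begin{equation}\label{eq:moments}
\|U(x)\|_{12}\le\frac C{\sqrt\phi},\qquad
\|\nabla U(x)\|_{12}\le C\sqrt{\frac\Sigma\phi},\qquad
\|\nabla^2U(x)\|_{12}\le\frac{CK}{\sqrt\phi}.
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
\sum_{p\in\mW}\frac{\E|u_p(0)|^2}{|p|^2}\ \ge\ \Sigma-\frac C\phi .
\end{equation}
\end{lemm}

\begin{proof}
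Condition on the initial positions. By~\eqref{eq:velocities}, the vector $(v_j(0)/\theta)_{j\le N}$ is a centred Gaussian vector whose covariance is an orthogonal projection. Hence, for a multi-index $a$, each component of $\partial^aU(x)$ is a centred Gaussian variable with variance at most
\[
\frac1N\sum_{j=1}^N\bigl|\partial^a\mO(x-x_j(0))\bigr|^2\ \le\ \frac C\phi\sum_{p\in\mW}|p|^{2|a|-4}.
\]
Here we applied Lemma~\ref{lem:sampling} to the entries of $\partial^a\mO(x-\cdot)$. This bound holds for every configuration in $\mathcal X_N^\varepsilon$ and every $x$. For $|a|=0,1,2$, the last sum is at most $C$, $\Sigma$ and $CK^2$ respectively. This proves~\eqref{eq:moments}.

Let $\rho_p\doteq N^{-1}\sum_je^{-\mathrm ip\cdot x_j(0)}$. The conditional expectation of $|u_p(0)|^2$ is
\[
\frac1N\sum_{j,l}\Bigl(\delta_{jl}-\frac1N\Bigr)e^{-\mathrm ip\cdot(x_j(0)-x_l(0))}=1-|\rho_p|^2 .
\]
Lemma~\ref{lem:sampling} gives $\sum_{p\in\mW}|\rho_p|^2\le C/\phi$, and~\eqref{eq:energy} follows.
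\end{proof}

\subsection{Line integral and displacement}

The next lemma compares two ways of testing the motion against $U$. The first uses the whole trajectory, and reduces exactly to an autocorrelation of the gas. It is an exact version of the mode coupling vertex of~\cite{EHL}. The second uses only the endpoints.

\begin{lemm}[Exchangeability identities]\label{lem:exch}
For every $t>0$,
\begin{align}
\E\int_0^tU(x_1(s))\cdot v_1(s)\,\dd s&=\Pe\sum_{p\in\mW}\frac1{|p|^2}\int_0^t\E\bigl[u_p(0)\,\overline{u_p(s)}\bigr]\dd s,\label{eq:line}\\
\E\bigl[U(x_1(0))\cdot g(Y(t))\bigr]&=\sum_{p\in\mW}\frac1{|p|^2}\,\E\bigl[u_p(0)F_p(t)\bigr].\label{eq:chord}
\end{align}
\end{lemm}

\begin{proof}
The field $U$ is a symmetric function of the disks, and the law of the trajectories is symmetric. In both left-hand sides we may therefore replace the first disk by an average over all disks. For~\eqref{eq:line}, we then use
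\[
\frac1N\sum_{j=1}^Ne_p\cdot v_j(s)\,e^{\mathrm ip\cdot x_j(s)}=\Pe\;\overline{u_p(s)} .
\]
For~\eqref{eq:chord}, we use the definition of $F_p$ and the identity $g(Y(t))=g(x_1(t)-x_1(0))$, which holds because $g$ is periodic.
\end{proof}

The right-hand side of~\eqref{eq:line} is of order $\Pe\,t\,\Sigma$ as long as the shear modes have not relaxed. We now show that the two left-hand sides differ by a term of order $\sqrt\Sigma$ only.

\section{Geometric control of the loops}\label{sec:loops}

\begin{prop}[Loops do not carry the flow]\label{prop:loops}
Assume {\rm(H2)}, {\rm(H3)} and $2\pi\le K\le\min(\varepsilon^{-1},(\Gamma t)^{-1/2})$. Then
\begin{equation}\label{eq:loops}
\E\,\Bigl|\int_0^tU(x_1(s))\cdot v_1(s)\,\dd s-U(x_1(0))\cdot g(Y(t))\Bigr|\ \le\ C\,\Gamma t\,\sqrt{\frac{1+\Sigma}\phi}.
\end{equation}
\end{prop}

The field $U$ and the trajectory depend on each other in an unknown way, so we only use H\"older's inequality to separate them. Cutting the time interval into dyadic pieces would lose a factor $\log N$. We cut in space instead, and treat all short times at once through (H2). We set
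\[
r\doteq\sqrt{\Gamma t}\le\frac1{2\pi},\qquad A\doteq\sqrt{(1+\Sigma)/\phi},
\]
and, for $y\in\T^2$, we write $|y|$ for its distance to the origin.

\subsection{The trajectory as a current}

As in~\cite{FGGT}, we regard the path as a linear form on vector fields, and measure it in a negative Sobolev norm. For a smooth vector field $f$ on $\T^2$, possibly random, let
\[
I[f]\doteq\int_0^tf(Y(s))\cdot v_1(s)\,\dd s .
\]

\begin{lemm}[Sobolev norm of the current]\label{lem:current}
Assume {\rm(H2)}. For every $R\in[r,1]$, there is a random variable $\mJ_R\ge0$ such that $\|\mJ_R\|_2\le Cr/R$ and, almost surely, for all smooth $f$,
\[
|I[f]|\le\mJ_R\,\bigl\|(1-R^2\Delta)f\bigr\|_{L^2(\T^2)} .
\]
\end{lemm}

\begin{proof}
For $k\in\Lambda$, let $\Phi_k\doteq\int_0^te^{\mathrm ik\cdot Y(s)}v_1(s)\,\dd s$. The path has finite length, so $I[f]=\sum_k\hat f(k)\cdot\Phi_k$. The Cauchy--Schwarz inequality gives the stated bound with
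\[
\mJ_R^2\doteq\sum_{k\in\Lambda}\frac{|\Phi_k|^2}{(1+R^2|k|^2)^2}.
\]
The vector $\Phi_k$ differs from the integral in~\eqref{eq:coeff} by the phase $e^{-\mathrm ik\cdot x_1(0)}$. Hence (H2) gives $\E|\Phi_k|^2\le4r^2$ for $|k|\le\theta/\Gamma$. For the other modes, stationarity gives $\E|\Phi_k|^2\le t^2\,\E|v_1(0)|^2\le2\theta^2t^2$. Therefore
\[
\E\mJ_R^2\le4r^2\sum_{k\in\Lambda}\frac1{(1+R^2|k|^2)^2}+\frac{2\theta^2t^2}{R^4}\sum_{|k|>\theta/\Gamma}\frac1{|k|^4}
\le C\,\frac{r^2}{R^2}+C\,\frac{r^4}{R^4}.
\]
We conclude with $R\ge r$.
\end{proof}

\subsection{Subtracting the displacement}

Let $Dg(y)=\mathrm{diag}(\cos2\pi y_1,\cos2\pi y_2)$ be the Jacobian matrix of $g$, and define the random periodic field
\[
W(y)\doteq U(x_1(0)+y)-Dg(y)\,U(x_1(0)).
\]
The second term is the gradient of $y\mapsto U(x_1(0))\cdot g(y)$, and $g(0)=0$. So the quantity to be estimated in~\eqref{eq:loops} is exactly $\E|I[W]|$.

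By Lemma~\ref{lem:static} and the inequality $K\le1/r$, we have for every $y\in\T^2$
\begin{equation}\label{eq:W}
\|\nabla W(y)\|_{12}\le CA,\qquad\|\nabla^2W(y)\|_{12}\le\frac{CA}r,\qquad\|W(y)\|_{12}\le CA\,|y| .
\end{equation}
The third bound follows from the first by integration along a segment, since $W(0)=0$.

\subsection{Dyadic decomposition and conclusion}

Let $R_j\doteq2^jr$, and let $n\ge0$ be the largest integer such that $R_n<1/4$. Fix a smooth function $\vartheta:\R^2\to[0,1]$ equal to $1$ on the unit disk and to $0$ outside the disk of radius $2$. For $0\le j\le n$, the function $\vartheta_j\doteq\vartheta(\cdot/R_j)$ is supported in a disk of radius less than $1/2$, and we view it as a function on $\T^2$. Set
\[
\chi_0\doteq\vartheta_0,\qquad\chi_j\doteq\vartheta_j-\vartheta_{j-1}\quad(1\le j\le n),\qquad\chi_{n+1}\doteq1-\vartheta_n .
\]
These functions add up to $1$. For $0\le j\le n+1$, the function $\chi_j$ is supported in $\{|y|\le4R_j\}$, and its derivatives of order $l\le2$ are bounded by $CR_j^{-l}$. For $j=n+1$ the support condition holds because $1/4\le R_{n+1}<1/2$.

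If $j\ge1$, then $\chi_j$ vanishes on $\{|y|\le R_{j-1}\}$. Consequently $I[\chi_jW]=0$ outside the event
\[
E_j\doteq\Bigl\{\sup_{s\le t}|Y(s)|\ge R_{j-1}\Bigr\}.
\]
Let $E_0$ be the whole probability space. By (H3),
\begin{equation}\label{eq:Ej}
\Pro(E_j)\le2^{6}\,2^{-6j},\qquad0\le j\le n+1 .
\end{equation}

Put $f_j\doteq(1-R_j^2\Delta)(\chi_jW)$. The Leibniz rule, the bounds~\eqref{eq:W} and $R_j\ge r$ give
\[
\|f_j(y)\|_{12}\le C\Bigl(AR_j+\frac{AR_j^2}r\Bigr)\le\frac{CAR_j^2}r .
\]
The function $f_j$ is supported in a deterministic set of area at most $CR_j^2$. Minkowski's integral inequality thus yields
\[
\bigl\|\,\|f_j\|_{L^2(\T^2)}\bigr\|_{12}\le\Bigl(\int_{\T^2}\|f_j(y)\|_{12}^2\,\dd y\Bigr)^{1/2}\le\frac{CAR_j^3}r .
\]
We now apply Lemma~\ref{lem:current} with $R=R_j$, and H\"older's inequality with $\frac5{12}+\frac12+\frac1{12}=1$. Together with~\eqref{eq:Ej}, this gives
\[
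\E\bigl|I[\chi_jW]\bigr|\le\Pro(E_j)^{5/12}\,\|\mJ_{R_j}\|_2\,\bigl\|\,\|f_j\|_{L^2(\T^2)}\bigr\|_{12}
\le C\,2^{-5j/2}\,\frac r{R_j}\,\frac{AR_j^3}r=CAr^2\,2^{-j/2}.
\]
Summing over $j$, we obtain $\E|I[W]|\le CAr^2$. This proves Proposition~\ref{prop:loops}.\qed

\section{Proof of the main results}\label{sec:proofs}

\subsection{Advection on every scale}

We prove Theorem~\ref{theo:quant}. By stationarity,
\[
\re\E\bigl[u_p(0)\overline{u_p(s)}\bigr]=\E|u_p(0)|^2-\tfrac12\,\E|u_p(s)-u_p(0)|^2 .
\]
By (H1) and~\eqref{eq:energy}, the real number~\eqref{eq:line} is therefore at least $\Pe\,t\,(\frac34\Sigma-C/\phi)$. Proposition~\ref{prop:loops} and~\eqref{eq:chord} then give
\begin{equation}\label{eq:balance}
\sum_{p\in\mW}\frac{\re\E[u_p(0)F_p(t)]}{|p|^2}\ \ge\ \Pe\;t\,\Bigl(\frac34\,\Sigma-\frac C\phi-C\,\frac\Gamma\Pe\sqrt{\frac{1+\Sigma}\phi}\,\Bigr).
\end{equation}

For $\varrho\ge2\pi$, the annulus $\{\varrho\le|p|<2\varrho\}$ contains at least $c\varrho^2$ points of $\Lambda$, with $c>0$ absolute. Since $\phi\le4/\pi$, a large $C_1$ ensures $K\ge2K_0$. Then $\Sigma\ge c'\log(K/K_0)\ge c'M$, with $c'>0$ absolute. If $C_1$ is large enough, it follows that $\Sigma\ge1$ and that each of the two negative terms in the bracket of~\eqref{eq:balance} is at most $\Sigma/8$ in absolute value. This proves the first inequality in~\eqref{eq:main}.

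Since $\|u_p(0)\|_2\le1$, the Cauchy--Schwarz inequality now gives
\[
\frac12\,\Pe\;t\,\Sigma\le\sum_{p\in\mW}\frac{\|F_p(t)\|_2}{|p|^2}\le\frac{\sqrt\Sigma}{K_0}\Bigl(\sum_{p\in\mW}\E|F_p(t)|^2\Bigr)^{1/2}.
\]
As $\Sigma\ge1$, this is the second inequality.\qed

\subsection{Passing to the limit}

Assume now normal transport, with $\Pe\ge P_0>0$ for all large $N$. Increasing $\Gamma$ only weakens (N1) and (N2). We may therefore suppose that the upper limit in (N2) is strictly less than $\Gamma$. By Brownian scaling and Markov's inequality for the sixth moment of the maximum, we may also suppose that the limit $B$ in (N3) satisfies
\[
\Pro\Bigl(\sup_{s\le t}|B(s)|\ge2^j\sqrt{\Gamma t}\Bigr)\le\tfrac12\,2^{-6j}\qquad\text{for all }t\in(0,1],\ j\ge1 .
\]
Choose, independently of $N$,
\[
K_0=2\pi,\qquad K=2\pi\exp\Bigl(\frac{C_1}\phi\Bigl(1+\frac{\Gamma^2}{P_0^2}\Bigr)\Bigr),\qquad T=\min\Bigl(1,\frac1{4\Gamma K^2}\Bigr),
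\]
and fix $t\in(0,T]$. We check the assumptions of Theorem~\ref{theo:quant} for large $N$.

Conditions~\eqref{eq:window} and (H2) are clear. Condition (H3) involves finitely many closed events, so it follows from (N3) and the portmanteau theorem. Finally, $\E|u_p(s)-u_p(0)|^2\le4$, so (N1) and the reverse Fatou lemma give
\[
\limsup_N\frac1t\int_0^t\E|u_p(s)-u_p(0)|^2\,\dd s\le|p|^2\,\Gamma t\le\frac14
\]
for each of the finitely many $p\in\mW$. This gives (H1).

Theorem~\ref{theo:quant} thus provides, for every large $N$, some $p\in\mW$ such that $|\E[u_p(0)F_p(t)]|\ge\Pe\,t/2$. For two functions $\varphi,h$ on the torus, and for $k\in\Lambda$, define
\[
\Pi_t[\varphi,h]\doteq\frac1N\sum_{j=1}^N\varphi(x_j(0))\,h(x_j(t)),\qquad
G_{p,k}\doteq\Pi_t\bigl[e^{\mathrm i(p-k)\cdot x},\,e^{\mathrm ik\cdot x}\bigr].
\]
Expanding the sines in $g$, we write $F_p(t)$ as a linear combination of the four variables $G_{p,k}$ with $|k|=2\pi$. The coefficients have modulus at most $1/(4\pi)$. Setting $\mathcal P\doteq\mW\times\{k\in\Lambda\,;\,|k|=2\pi\}$, we obtain for all large $N$
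\begin{equation}\label{eq:G}
\max_{(p,k)\in\mathcal P}\bigl|\E[u_p(0)\,G_{p,k}]\bigr|\ \ge\ \frac\pi2\,\Pe\;t\ \ge\ \Pe\;t .
\end{equation}

\subsection{Failure of the law of large numbers}

We prove Theorem~\ref{theo:LLN}. The mode $u_p(0)$ is centred and has norm at most one. By~\eqref{eq:G}, some $G_{p,k}$ with $(p,k)\in\mathcal P$ therefore has standard deviation at least $\Pe\,t$. Write, with $q=p-k$,
\[
e^{\mathrm iq\cdot x}=(1+\cos q\cdot x)+\mathrm i\,(1+\sin q\cdot x)-(1+\mathrm i),\qquad e^{\mathrm ik\cdot x}=\cos k\cdot x+\mathrm i\sin k\cdot x .
\]
Let $\mF$ be the family of pairs
\[
(\varphi_0,h)\in\{1,\ 1+\cos q\cdot x,\ 1+\sin q\cdot x\}\times\{\cos k\cdot x,\ \sin k\cdot x\},\qquad(p,k)\in\mathcal P .
\]
Each $G_{p,k}$ is a linear combination of the variables $\Pi_t[\varphi_0,h]$, with coefficients whose moduli add up to $2(2+\sqrt2)<7$. Hence, for all large $N$,
\begin{equation}\label{eq:Pi}
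\max_{(\varphi_0,h)\in\mF}\Var\bigl(\Pi_t[\varphi_0,h]\bigr)\ge\frac{\Pe^2\,t^2}{49}.
\end{equation}

Given the initial state of the gas, $\tilde\pi_t[h]$ has mean $\Pi_t[\varphi_0,h]$ and variance at most $2/\lambda$. The first fact and~\eqref{eq:Pi} imply~\eqref{eq:var}.

Since $\mF$ is finite, one fixed pair achieves~\eqref{eq:Pi} along a subsequence. Suppose that $\lambda\to\infty$ and that the corresponding $\tilde\pi_t[h]$ converges in probability to a constant. Then so does $\Pi_t[\varphi_0,h]$. This variable is bounded by $2$, so its variance tends to zero, which contradicts~\eqref{eq:Pi}.

Finally, let $H_j\doteq\varphi_0(x_j(0))\,h(x_j(t))$. By symmetry,
\[
\Var\bigl(\Pi_t[\varphi_0,h]\bigr)=\frac1N\Var(H_1)+\Bigl(1-\frac1N\Bigr)\mathrm{Cov}(H_1,H_2).
\]
So $\mathrm{Cov}(H_1,H_2)$ does not tend to zero, and the first two disks do not become independent.\qed

\subsection{Fluctuation fields and time scale}

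We prove Theorem~\ref{theo:fluct}. For $\varphi_0=1$, the variables $(L_i-\alpha)/\sqrt{\alpha(1-\alpha)}$ are independent, centred, of variance one, and independent of the gas. Averaging over them gives
\[
\E\bigl[u_p(0)\,\zeta_0(p-k)\,\zeta_t(k)\bigr]=\E\bigl[u_p(0)\,G_{p,k}\bigr].
\]
Thus~\eqref{eq:triple} is~\eqref{eq:G}. Moreover,
\[
\E|u_p(0)|^4\le3,\qquad\E|\zeta_s(k)|^4\le3+\frac1{N\alpha(1-\alpha)}\le5 .
\]
The three factors are therefore uniformly integrable, and so is their product, which is bounded in $L^{4/3}$. A Gaussian limit along a subsequence would be centred, so its third moments would vanish. The left-hand side of~\eqref{eq:triple} would then tend to zero along this subsequence, which is impossible.\qed

\medskip
To prove Corollary~\ref{cor:div}, suppose that $\Pe$ does not tend to zero. It is then bounded below along a subsequence. The proofs above apply along this subsequence, and contradict both Fick's law and the Gaussian convergence.\qed

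\appendix
\section{Sampling inequality}\label{app}

The following bound, of Plancherel--P\'olya or large sieve type, is the only place where the exclusion condition is used.

\begin{lemm}\label{lem:sampling}
Let $(x_1,\dots,x_N)\in\mathcal X_N^\varepsilon$ and $2\pi\le K\le1/\varepsilon$. For every trigonometric polynomial $\chi(x)=\sum_{p\in\Lambda,\,|p|\le K}a_pe^{\mathrm ip\cdot x}$,
\[
\frac1N\sum_{j=1}^N|\chi(x_j)|^2\le\frac C\phi\sum_p|a_p|^2 .
\]
Moreover, the numbers $\rho_p=N^{-1}\sum_je^{-\mathrm ip\cdot x_j}$ satisfy $\sum_{|p|\le K}|\rho_p|^2\le C/\phi$.
\end{lemm}

\begin{proof}
The disks $B_j$ of centre $x_j$ and radius $\varepsilon/2$ are disjoint. The Sobolev embedding of $H^2$ in $C^0$, rescaled to $B_j$, gives
\[
|\chi(x_j)|^2\le\frac C{\varepsilon^2}\int_{B_j}\bigl(|\chi|^2+\varepsilon^2|\nabla\chi|^2+\varepsilon^4|\nabla^2\chi|^2\bigr).
\]
We sum over $j$, and use Parseval's identity together with $\varepsilon|p|\le1$ and $N\varepsilon^2=\phi$. This is the first inequality.

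For the second, take $a_p=\rho_p$ and let $S=\sum_{|p|\le K}|\rho_p|^2$. Then $S=N^{-1}\sum_j\chi(x_j)$. The Cauchy--Schwarz inequality and the first part give $S^2\le CS/\phi$.
\end{proof}

In a film of thickness $m\varepsilon$, the disks $B_j$ centred at the projected positions cover each point at most $C_d\,m^{d-2}$ times. The same proof applies with this additional factor.

\end{document}
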